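\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cX{\mathcal{X}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\eps{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\title{On the global controllability of the Vlasov-Poisson system\\ by nonnegative solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Vlasov-Poisson system on the torus of dimension two or three, for plasmas and for gravitating matter, with a control which absorbs and emits particles in an arbitrary open set $\omega$. We prove that two states of equal mass and of any size, each having some particles in $\omega$, can be joined exactly by a classical solution which stays nonnegative and keeps its mass. This leads to a complete description of the reachable states. Under these constraints there is a positive minimal control time, which for small data is of the order of the plasma period.
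\end{abstract}

\section{Introduction and main results}

Let $n\in\{2,3\}$, let $\T^n=\R^n/\Z^n$, and let $\omega$ be a nonempty open subset of $\T^n$. This paper deals with the controlled Vlasov-Poisson system
\begin{gather}
\label{Vlasov}
\partial_t f+v\cdot\nabla_x f+\nabla_x\Phi\cdot\nabla_v f=G,\qquad x\in\T^n,\quad v\in\R^n,\\
\label{Poisson}
\Delta_x\Phi=\kappa\Big(\int_{\R^n}f\,dv-\int_{\T^n\times\R^n}f\,dv\,dx\Big).
\end{gather}
The unknown $f(t,x,v)$ is a density of particles in phase space. These are electrons moving among fixed ions when $\kappa=1$, and gravitating masses when $\kappa=-1$. The control $G(t,x,v)$ vanishes for $x\notin\omega$. It represents a device which removes particles and puts them back. For the model to keep this meaning, one needs
\begin{equation}
\label{Physical}
f\geq0,\qquad \int_{\T^n\times\R^n}f(t,x,v)\,dx\,dv=M\quad\text{for all }t .
\end{equation}
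The problem is to decide whether two given nonnegative states $f_0$ and $f_1$ of mass $M$ can be joined by a solution of \eqref{Vlasov}--\eqref{Physical}.

The controllability of \eqref{Vlasov}--\eqref{Poisson} was first studied by Glass \cite{G}. He proved, in any time, a result for small data when $n=2$ and $\omega$ is arbitrary, and a result for large data in any dimension when $\omega$ contains a closed hyperplane of the torus. Glass and Han-Kwan \cite{GHK} extended both theorems to bounded external forces, and the first one to a class of magnetic fields. Local results for the Vlasov-Maxwell and Vlasov-Navier-Stokes systems followed \cite{GHK2,Moy}. When $\omega$ is a small ball, \cite{G,GHK} cover neither large data nor the dimension three. Moreover, the solutions built in these two papers keep their mass but not their sign. They are perturbations of a reference solution of zero integral, which amounts to placing in $\omega$ charges of both signs and of unrestricted size.

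The sign condition changes the nature of the problem. Under \eqref{Physical} the control can only use the particles that it has collected, and these may be a tiny fraction of the whole. The field that they create is then much weaker than the self-consistent one, and one has to follow a large solution of the nonlinear system for a long time. For heat and wave equations, constraints of this type have been studied in \cite{LTZ,PZ1,PZ2}.

Concerning the Cauchy problem, global classical solutions were obtained by Ukai and Okabe \cite{UO} for $n=2$. For $n=3$ they are due to Pfaffelmoser \cite{Pf}, Schaeffer \cite{Sch} and Lions and Perthame \cite{LP} in the whole space, and to Batt and Rein \cite{BR} in the torus. Data without compact support in the torus are considered in \cite{Pal,CC}. We need bounds which are uniform in time, in the presence of absorption, and we shall prove them directly.

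\medskip
We work with the class of data of the global theorem of \cite{GHK}. Fix $\gamma>n$, write $\jp v=(1+|v|^2)^{1/2}$, and let $\cD$ be the set of nonnegative $f\in C^1(\T^n\times\R^n)$ such that
\begin{equation}
\label{Decay}
|f|\leq C\jp v^{-\gamma-2},\qquad |\nabla_{x,v}f|\leq C\jp v^{-\gamma}
\end{equation}
for some $C$. A \emph{trajectory} is a function $f\in C^1([0,T]\times\T^n\times\R^n)$ which satisfies \eqref{Decay} uniformly in time and solves \eqref{Vlasov}--\eqref{Poisson} for a continuous control $G=O(\jp v^{-\gamma})$ vanishing for $x\notin\omega$. It is determined by $f(0)$ and $G$ (see Section \ref{SS:Cauchy}). We call it \emph{physical} if \eqref{Physical} holds, in which case $\int G\,dx\,dv=0$ at all times. We call it \emph{free} if $G=0$.

\subsection{Results on global controllability}

In all the statements, $n\in\{2,3\}$, $\kappa=\pm1$, and $\omega$ is an arbitrary nonempty open set.

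\begin{thm}[Global result]
\label{Thm:Main}
Let $f_0,f_1\in\cD$ have the same mass. Assume that neither of them vanishes identically on $\omega\times\R^n$. Then there is $T_0>0$ such that, for every $T\geq T_0$, there exists a physical trajectory with $f(0)=f_0$ and $f(T)=f_1$.
\end{thm}

There is no restriction on the size of the data, and the mass initially present in $\omega$ may be as small as one likes. In the gravitational case, for instance, a tightly bound cluster lying far from $\omega$ can be removed entirely, starting with an arbitrarily small amount of matter.

Some matter is needed, however, and this is the only obstruction. Let us say that $f_0\in\cD$ is \emph{visible} if there are $t\geq0$ and a free trajectory on $[0,t]$, starting from $f_0$, such that $f(t)$ does not vanish identically on $\omega\times\R^n$. We write $\check f(x,v)=f(x,-v)$.

\begin{thm}[Reachable states]
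\label{Thm:Reach}
Let $f_0,f_1\in\cD$ have the same mass. There exists a physical trajectory from $f_0$ to $f_1$, in some time, if and only if one of the following holds:
\begin{enumerate}
\item[(i)] a free trajectory goes from $f_0$ to $f_1$;
\item[(ii)] $f_0$ and $\check f_1$ are both visible.
\end{enumerate}
\end{thm}

\noindent
{\bf Examples.}
\begin{enumerate}
\item A state whose spatial density is positive, such as a Maxwellian or a two-stream equilibrium, satisfies the assumption of Theorem \ref{Thm:Main} for every $\omega$.
\item Nonzero states which are not visible exist for $\kappa=-1$. Let $f=(\Phi(x_1)-|v|^2/2)_+^2$, whose density is $c_n\Phi_+^{2+n/2}$ with $c_n>0$. The solution of $y''=1-c_ny_+^{2+n/2}$, $y(0)=-1$, $y'(0)=0$ is periodic, say of period $\ell$. For $\Phi(x_1)=\ell^{4/(n+2)}y(\ell x_1)$, the function $f$ is a stationary free trajectory which vanishes on a slab around $\{x_1=0\}$. It is not visible if $\omega$ lies in this slab.
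\end{enumerate}

\subsection{Results on the minimal time}

Let $T_{\min}(f_0,f_1)$ be the infimum of the durations of the physical trajectories from $f_0$ to $f_1$. Unlike the results of \cite{G,GHK}, Theorem \ref{Thm:Main} cannot hold in arbitrary time, even for small data.

\begin{thm}[Minimal time]
\label{Thm:Time}
Let $f_0$ and $f_1$ be as in Theorem \ref{Thm:Main}. Assume that they differ at some point $(x_*,v_*)$ with $x_*\notin\overline\omega$. Then $T_{\min}(f_0,f_1)>0$. If moreover $v_*=0$, there are $c,C>0$ such that for all small $\eps>0$,
\[
c\,\eps^{-1/2}\leq T_{\min}(\eps f_0,\eps f_1)\leq C\,\eps^{-1/2}.
\]
\end{thm}

The period of the plasma oscillations at density $\eps M$ is $2\pi(\eps M)^{-1/2}$, so that this is the time scale of the control problem for small data.

Our proof uses the conservation of momentum in an essential way, and it does not cover the external forces of \cite{GHK}.

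\subsection{Organization of the paper}

Section \ref{Sec:Strategy} describes the method and contains an existence lemma. In Section \ref{Sec:Limit} we introduce a limit system and show that its solutions vanish in finite time. Theorems \ref{Thm:Main} and \ref{Thm:Reach} are deduced in Section \ref{Sec:Global}, and Theorem \ref{Thm:Time} is proved in Section \ref{Sec:Time}.

\section{Strategy of the proofs}
\label{Sec:Strategy}

\subsection{Notations}

We write $z=(x,v)$ and $\rho_f=\int f\,dv$. The field created by a density $\rho$ is
\[
\cE[\rho]=\kappa\nabla\Delta^{-1}\Big(\rho-\int_{\T^n}\rho\Big).
\]
It is the convolution of $\rho$ with an odd kernel bounded by $C\dist(x,0)^{1-n}$. Hence $\cE$ is bounded on $L^1$ and on $L^\infty$, and
\begin{equation}
\label{Action}
\int_{\T^n}\rho\,\cE[\rho]\,dx=0 .
\end{equation}
We shall also use the classical estimates
\begin{equation}
\label{Elliptic}
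\|\nabla\cE[\rho]\|_{C^{1/2}}\leq C\|\rho\|_{W^{1,\infty}},\qquad
\|\nabla\cE[\rho]\|_\infty\leq C(1+\|\rho\|_\infty)\log(2+\|\nabla\rho\|_\infty).
\end{equation}

Let $\cX_T$ be the space of vector fields $E$ on $[0,T]\times\T^n$ such that $E$ and $\nabla_xE$ are continuous. For $E\in\cX_T$ we set $\cT_E=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v$. We denote by $Z_E(s,t,z)=(X_E,V_E)(s,t,z)$ the position at time $s$ of the characteristic of $\cT_E$ which is at $z$ at time $t$. This flow is $C^1$ and preserves the Lebesgue measure. With
\[
L_E(t)=\exp\int_0^t\big(1+\|\nabla_xE(s)\|_\infty\big)\,ds,
\]
Gronwall's lemma gives, for $s,s'\in[0,t]$,
\begin{equation}
\label{Flow}
|\nabla_zZ_E(s,s',z)|\leq L_E(t),\qquad
|Z_E-Z_{E'}|(s,s',z)\leq L_E(t)\int_0^t\|(E-E')(\tau)\|_\infty\,d\tau .
\end{equation}
Note that the second bound involves the gradient of only one of the two fields.

\subsection{On the scaling properties of the system}
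\label{SS:Scaling}

As in \cite{G,GHK} we use two symmetries, both of which respect \eqref{Physical}. Let $f$ be a trajectory on $[0,T]$ from $f_0$ to $f_1$. For $\lambda>0$,
\begin{equation}
\label{Scaling}
f^\lambda(t,x,v)=\lambda^{2-n}f(\lambda t,x,v/\lambda)
\end{equation}
is a trajectory on $[0,T/\lambda]$. Also, $f(T-t,x,-v)$ is a trajectory from $\check f_1$ to $\check f_0$.

We fix once and for all a function $h\in C_c^\infty(\omega\times\R^n)$ which is nonnegative, even in $v$, and of integral one. The state $Mh$ is a stationary physical trajectory, in which the control holds all the particles inside $\omega$. By reversibility, it is enough to reach this state.

\begin{prop}
\label{Prop:Store}
Let $f_0\in\cD$ have mass $M$ and not vanish identically on $\omega\times\R^n$. There exist $T>1$ and a physical trajectory on $[0,T]$ such that $f(0)=f_0$, $G(0)=0$, and $f(t)=Mh$ for $t\in[T-1,T]$.
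\end{prop}

\subsection{General strategy}

A particle may avoid $\omega$ because it is slow, because it travels fast in a rational direction, or because it is trapped by the other particles. In \cite{G,GHK} the first two obstructions are removed by Coron's return method \cite{Cor}, with potentials which are harmonic outside $\omega$ and as strong as necessary. The particles are then absorbed as they cross $\omega$, and their own field is a perturbation. We keep the idea of absorbing the particles along a reference solution, but the reference solution is of a different kind.

\medskip\noindent
{\bf Step 1. A weak field which always pushes the same way.} The particles collected in $\omega$ are emitted again as a very fast beam, in an irrational direction $e$. At infinite speed, the only restriction on the density of such a beam is that it is constant along $e$ outside $\omega$. We choose it so that the component along $e$ of its field is a positive constant outside $\omega$.

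\medskip\noindent
{\bf Step 2. Decay of the mass.} The remaining particles exert no net force on themselves. Their momentum along $e$ therefore receives a contribution proportional to their mass $m(t)$, however weak the beam is. On the other hand the field of the beam has a periodic potential, so that their energy stays bounded. This forces $\int_0^\infty m(t)\,dt<\infty$.

\medskip\noindent
{\bf Step 3. Extinction.} The velocities of the particles which have not been absorbed lie near finitely many rational hyperplanes. Using this, we bound the time average of their field along any characteristic by a positive power of $m(t)$. It follows that all characteristics are absorbed before some finite time.

\medskip\noindent
{\bf Step 4. Beams of finite speed.} The last property is stable under perturbations of the field. We can thus replace the ideal beam by a nonnegative solution of the Vlasov equation, which is absorbed in its turn at the end.

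\subsection{On the existence and uniqueness of solutions}
\label{SS:Cauchy}

All the nonlinear systems below have the form $E=\cE[\varrho[E]]$, where $\varrho[E]$ is a density obtained by transport in the field $E$. We say that a map $\varrho:\cX_T\to C^0([0,T]\times\T^n)$ is \emph{regular} if for each $B>0$ there is $C_B$ such that, whenever $\|E\|_\infty,\|E'\|_\infty\leq B$ and $t\in[0,T]$,
\begin{equation}
\label{Regular}
\begin{gathered}
\|\nabla_x\varrho[E](t)\|_\infty\leq C_BL_E(t),\\
\|(\varrho[E]-\varrho[E'])(t)\|_\infty\leq C_BL_E(t)\int_0^t\|(E-E')(s)\|_\infty\,ds.
\end{gathered}
\end{equation}
For $A>0$, let $\Pi_A(y)=\max(-A,\min(y,A))$. The next lemma is the usual iteration for the Vlasov-Poisson system (see \cite{Rein}), made global by a truncation.

\begin{lem}
\label{Lem:FP}
If $\varrho$ is regular and $A>0$, there is a unique $E\in\cX_T$ such that $E=\cE[\Pi_A\varrho[E]]$. It satisfies $\|E\|_\infty\leq C_nA$, where $C_n$ depends only on $n$.
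\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:FP}]
Set $E_0=0$ and $E_{j+1}=\cE[\Pi_A\varrho[E_j]]$. These fields are bounded by $C_nA$ and belong to $\cX_T$ by \eqref{Elliptic}. From \eqref{Elliptic} and \eqref{Regular} we get
\[
\|\nabla E_{j+1}(t)\|_\infty\leq C_1+C_1\int_0^t\|\nabla E_j(s)\|_\infty\,ds,
\]
with $C_1$ independent of $j$. By induction $\|\nabla E_j(t)\|_\infty\leq C_1e^{C_1t}$. Thus $L_{E_j}(T)$ is bounded, $\nabla E_j(t)$ is bounded in $C^{1/2}$, and
\[
\|(E_{j+1}-E_j)(t)\|_\infty\leq C\int_0^t\|(E_j-E_{j-1})(s)\|_\infty\,ds .
\]
The sequence converges uniformly, and by interpolation so do the gradients. The limit is a solution. Uniqueness follows from \eqref{Regular} and Gronwall's lemma.
\end{proof}

Let now $f$ and $\tilde f$ be two trajectories, with controls $G,\tilde G$. Their fields $E,\tilde E$ belong to $\cX_T$, and by \eqref{Decay},
\begin{equation}
\label{Difference}
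\cT_E(\tilde f-f)=(E-\tilde E)\cdot\nabla_v\tilde f+\tilde G-G,\qquad
\|(E-\tilde E)\cdot\nabla_v\tilde f\|_{L^1_{x,v}}\leq C\|\tilde f-f\|_{L^1_{x,v}} .
\end{equation}
If $G=\tilde G$ and $f(0)=\tilde f(0)$, Gronwall's lemma in $L^1$ gives $f=\tilde f$.

\section{Finite time extinction for a limit system}
\label{Sec:Limit}

In this section and the next one, $f_0$ is as in Proposition \ref{Prop:Store}.

\subsection{Design of the limit system}
\label{SS:Design}

{\bf The beam.} Choose $x_0\in\omega$ with $\rho_{f_0}(x_0)>0$, and $a\in C_c^\infty(\omega)$ with $a\geq0$, $\int a=1$ and $a(x_0)>0$. Let $e$ be a unit vector such that $|k\cdot e|\geq c|k|^{-n}$ for some $c>0$ and all $k\in\Z^n\setminus\{0\}$; almost every unit vector will do. By Fourier series, there is a real function $\psi\in C^\infty(\T^n)$ such that
\begin{equation}
\label{Psi}
e\cdot\nabla\psi=1-a .
\end{equation}
Set $\sigma=1+\kappa\delta\Delta\psi$, with $\delta>0$ so small that $\sigma\geq1/2$. Then $\int\sigma=1$ and $\cE[\sigma]=\delta\nabla\psi$, so that
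\begin{equation}
\label{Sigma}
e\cdot\nabla\sigma=-\kappa\delta\Delta a,\qquad e\cdot\cE[\sigma]=\delta(1-a).
\end{equation}
The first identity will allow us to realize $\sigma$ as the density of a beam. The second one is the property announced in Step 1.

A small part of the collected mass will stay in $\omega$, with the profile $h$. We fix $\theta\in(0,1)$ such that $\theta(\delta+\|\cE[\rho_h]\|_\infty)\leq\delta/2$. Then $\sigma_*=(1-\theta)\sigma+\theta\rho_h$ satisfies
\begin{equation}
\label{Push}
e\cdot\cE[\sigma_*]\geq\frac\delta2-\delta a\qquad\text{on }\T^n .
\end{equation}
Let $\alpha(t)$ be smooth and nondecreasing, equal to $0$ for $t\leq1$ and to $1-\theta$ for $t\geq2$.

\medskip\noindent
{\bf The absorption.} Let $\chi\in C^\infty(\R)$ be nonincreasing, with $\chi=1$ on $(-\infty,0]$, $\chi<1$ on $(0,\infty)$ and $\chi=0$ on $[1,\infty)$. For $E\in\cX_T$ we put
\begin{equation}
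\label{Dose}
D_E(t,z)=\int_0^ta(X_E(s,0,z))\jp{V_E(s,0,z)}\,ds,\qquad w_E(t,z)=f_0(z)\chi(D_E(t,z)).
\end{equation}
The distribution and the mass of the particles which have not yet been absorbed, and the collected mass, are
\[
p_E(t,z)=w_E(t,Z_E(0,t,z)),\qquad m_E(t)=\int w_E(t,z)\,dz,\qquad \mu_E(t)=M-m_E(t).
\]
The functions $p_E$ and $m_E$ are $C^1$, and $w_E$ and $m_E$ are nonincreasing in time. The function $\cT_Ep_E$ is nonpositive and vanishes where $a$ does. If $\|E\|_\infty,\|E'\|_\infty\leq B$, velocities vary by at most $TB$ along characteristics, and \eqref{Decay} and \eqref{Flow} give
\begin{equation}
\label{Boundsp}
\begin{gathered}
\jp v^2p_E+\jp v|\cT_Ep_E|\leq C_B\jp v^{-\gamma},\qquad |\nabla_zp_E|\leq C_BL_E(t)\jp v^{-\gamma},\\
|p_E-p_{E'}|\leq C_BL_E(t)\jp v^{-\gamma}\int_0^t\|(E-E')(s)\|_\infty\,ds .
\end{gathered}
\end{equation}
Here the variation of $D_E$ costs a factor $\jp v$, which is compensated by the stronger decay of $f_0$.

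\medskip\noindent
{\bf The limit system} is the equation
\begin{equation}
\label{Limit}
E=\cE[\varrho_\infty[E]],\qquad \varrho_\infty[E]=\rho_{p_E}+\mu_E(t)\big(\alpha(t)\sigma+(1-\alpha(t))\rho_h\big).
\end{equation}
By \eqref{Boundsp}, the map $\varrho_\infty$ is regular. This section is devoted to the following result.

\begin{prop}
\label{Prop:Ext}
The system \eqref{Limit} has a unique solution $E$ on $[0,\infty)$ which belongs to $\cX_T$ for all $T$. There is $T_1\geq2$ such that
\begin{equation}
\label{Extinction}
\forall z\in\T^n\times\R^n,\qquad \int_0^{T_1}a(X_E(s,0,z))\,ds\geq2 .
\end{equation}
In particular $p_E(t)=0$ for $t\geq T_1$.
\end{prop}

We consider a solution $E\in\cX_T$ of \eqref{Limit}. We drop the index $E$ and write $(X,V)(t,z)$ for $Z_E(t,0,z)$. We split $E=E_p+E_c$, where $E_p=\cE[\rho_p]$ and $E_c$ is the field of the collected particles. The field $E_c$ is bounded independently of $T$. Until the end of Section \ref{SS:Char}, the constants $C$ depend on $f_0$ and on the objects fixed above, \emph{but not on $T$}.

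\subsection{A bound on the energy}

The kinetic energy of the remaining particles and the one which has been absorbed are
\[
K(t)=\frac12\int w|V|^2\,dz,\qquad K_a(t)=\frac12\int_0^t\!\!\int|\partial_sw|\,|V|^2\,dz\,ds .
\]

\begin{lem}
\label{Lem:Energy}
For $t\in[0,T]$ one has $K(t)+K_a(t)+\|\rho_p(t)\|_{L^{(n+2)/n}}\leq C$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Energy}]
By \eqref{Boundsp}, $K^*=\sup_{[0,T]}K$ is finite. The functions $j=\int vp\,dv$ and $\vartheta=-\int\cT_Ep\,dv$ are continuous, and
\[
\partial_t\rho_p+\operatorname{div}j=-\vartheta,\qquad \vartheta\geq0,\qquad \int_0^T\!\!\int\vartheta\,dx\,dt\leq M .
\]
In particular $\rho_p\in C^1([0,T];H^{-1})$. Integrating $\partial_t(w|V|^2/2)$ first in time and then in $z$, we find
\[
K(t)+K_a(t)=K(0)+\int_0^t\!\!\int j\cdot(\nabla\Phi_p+\nabla\Phi_c)\,dx\,ds,
\]
where $\Phi_p$ and $\Phi_c$ are the potentials of zero mean of $E_p$ and $E_c$. The continuity equation gives
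\[
\int j\cdot\nabla\Phi_p=\frac12\frac d{dt}\int\rho_p\Phi_p+\int\vartheta\Phi_p,\qquad
\int j\cdot\nabla\Phi_c=\frac d{dt}\int\rho_p\Phi_c+\int\vartheta\Phi_c-\int\rho_p\partial_t\Phi_c .
\]
Since $\mu$ and $\alpha$ are monotone and bounded, $\|\Phi_c\|_\infty+\int_0^T\|\partial_t\Phi_c\|_\infty\,dt\leq C$. Therefore
\[
K(t)+K_a(t)\leq C+2M\sup_{[0,T]}\|\Phi_p\|_\infty .
\]
Optimizing $\rho_p\leq C\|f_0\|_\infty R^n+R^{-2}\int|v|^2p\,dv$ in $R$ yields $\|\rho_p\|_{L^{(n+2)/n}}\leq CK^{n/(n+2)}$. For $n\leq3$ the Green function of the torus lies in the dual space $L^{(n+2)/2}$, so that $\|\Phi_p\|_\infty\leq CK^{n/(n+2)}$. Hence $K^*\leq C+C(K^*)^{n/(n+2)}$, and the lemma follows.
\end{proof}

\subsection{Uniform estimates on the characteristics}
\label{SS:Char}

We follow the approach of Pfaffelmoser and Schaeffer \cite{Pf,Sch}. We count close encounters as in \cite{BR}, and we work with increments of the velocity as in \cite{Pal}. Lemma \ref{Lem:Slab} and part (b) of Lemma \ref{Lem:Lattice} are the two additional ingredients which let us close the estimate with the energy alone.

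For $Q\geq1$, consider the property
\begin{equation}
\tag{$H_Q$}
\int_I|E(s,X(s,z))|\,ds\leq Q\quad\text{for all $z$ and all intervals $I\subset[0,T]$ with $|I|\leq1/Q$.}
\end{equation}
It holds for some $Q$, because $E$ is bounded, and it implies $(H_{Q'})$ for $Q'\geq Q$. The constants below do not depend on $Q$. We first locate the velocities of the remaining particles.

\begin{lem}
\label{Lem:Slab}
There are a finite set $\mathcal K\subset\Z^n\setminus\{0\}$ and $C_0>0$, depending only on $a$, with the following property. If $(H_Q)$ holds, $t\geq1/Q$ and $p(t,x,v)>0$, then $v$ belongs to
\[
S_Q=\bigcup_{k\in\mathcal K}\{v\in\R^n\ :\ |k\cdot v|\leq C_0Q\}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Slab}]
Let $a_1$ be a nonconstant real trigonometric polynomial of mean one with $\|a-a_1\|_\infty\leq1/4$. Let $\mathcal K$ be the set of its nonzero frequencies. Fix $c\in(0,1]$ with $c\|\nabla a\|_\infty\leq1/8$.

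Suppose that $v\notin S_Q$, and follow the characteristic through $(t,x,v)$ for $s\in[t-c/Q,t]$. By $(H_Q)$, it stays within distance $c$ of $x-(t-s)v$. Along this segment, each mode $k\in\mathcal K$ has a mean value $O(1/(cC_0))$. So the mean value of $a$ along the characteristic is at least
\[
1-\frac14-\frac18-\frac{C}{cC_0}\geq\frac12
\]
if $C_0$ is large. For $C_0$ large, the speed is also at least $|v|-Q\geq2Q/c$. This time interval thus contributes at least $1$ to the quantity $D$ of \eqref{Dose}, and $p(t,x,v)=0$.
\end{proof}

Note that
\begin{equation}
\label{SlabMeasure}
|S_Q\cap B(0,R)|\leq CQR^{n-1}\qquad\text{for all }R>0 .
\end{equation}
In dimension three we also need to know that two particles seldom meet, unless their relative velocity is nearly parallel to a short lattice vector.

\begin{lem}
\label{Lem:Lattice}
Let $I$ be an interval with $|I|\leq1/Q$, let $u\in\R^3$, and let $Y\in C^1(I;\R^3)$ satisfy $|Y'-u|\leq2Q$. For $0<r\leq1/4$, let $\tau$ be the measure of $\{s\in I:\dist(Y(s),\Z^3)<r\}$.
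\begin{enumerate}
\item[(a)] If $|u|\geq4Q$, then $\tau\leq Cr/Q$.
\item[(b)] Let $1\leq q\leq r^{-1/5}$. If $\dist(u,\R\ell)\geq7qQ$ for all $\ell\in\Z^3$ with $0<|\ell|\leq q$, then $\tau\leq Cr/(qQ)$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Lattice}]
In both cases $|u|\geq4Q$, so that $Y'\cdot u\geq|u|^2/2$ and $|Y'|\leq3|u|/2$. The total time spent in one ball of radius $r$ is therefore at most $4r/|u|$. Let $\ell_1,\dots,\ell_N$ be the distinct lattice points whose ball is visited. Choose times $s_i$ with $|Y(s_i)-\ell_i|<r$, and number the points so that $s_1<\dots<s_N$. Then
\begin{equation}
\label{Gaps}
\tau\leq\frac{4rN}{|u|},\qquad s_{i+1}-s_i\geq\frac{|\ell_{i+1}-\ell_i|}{3|u|}.
\end{equation}
Thus $N\leq1+3|u|/Q$, which proves (a).

For (b), \eqref{Gaps} shows that at most $3|u|/(qQ)$ indices satisfy $|\ell_{i+1}-\ell_i|>q$. Fix $\ell$ with $0<|\ell|\leq q$, and let us count the indices such that $\ell_{i+1}-\ell_i=\ell$. Among the cross products of $\ell$ with the three basis vectors there is one, say $k$, for which
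\[
|k\cdot u|\geq\frac{|u\times\ell|}{\sqrt3}=\frac{|\ell|\dist(u,\R\ell)}{\sqrt3}\geq4|\ell|Q .
\]
It satisfies $k\in\Z^3$, $k\cdot\ell=0$ and $|k|\leq|\ell|$. The function $k\cdot Y$ is then monotone, with speed between $|k\cdot u|/2$ and $3|k\cdot u|/2$. Consequently the set $I'=\{s\in I:\dist(k\cdot Y(s),\Z)<qr\}$ has measure
\[
|I'|\leq\frac{Cqr}{|k\cdot u|}\Big(1+\frac{|k\cdot u|}Q\Big)\leq\frac{Cqr}Q .
\]
If $\ell_{i+1}-\ell_i=\ell$, then $k\cdot Y(s_i)$ and $k\cdot Y(s_{i+1})$ are within $qr$ of the same integer, and $[s_i,s_{i+1}]\subset I'$ by monotonicity. By \eqref{Gaps} this happens for at most $Cqr|u|/Q$ indices. Summing over the $O(q^3)$ vectors $\ell$, we get
\[
N\leq1+\frac{3|u|}{qQ}+\frac{Cq^4r|u|}Q\leq\frac{C|u|}{qQ},
\]
since $|u|\geq7qQ$ and $q^5r\leq1$. This proves (b).
\end{proof}

The next lemma is the central estimate.

\begin{lem}
\label{Lem:Force}
Assume $(H_Q)$. For every $z_*$ and every interval $I=[t_0,t_1]\subset[0,T]$ with $|I|\leq1/Q$,
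\[
\int_I|E_p(s,X(s,z_*))|\,ds\leq CQ^{1/2}\,m(t_0)^{1/49}.
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Force}]
For $r>0$, set
\[
\mathcal N(r)=\int_I\int w(s,z)\,\mathbf 1_{\{\dist(X(s,z),X(s,z_*))<r\}}\,dz\,ds .
\]
Clearly $\mathcal N(r)\leq m(t_0)/Q$. We claim that
\begin{equation}
\label{Claim}
\mathcal N(r)\leq CQ^{1/2}r^{n-1+1/24}.
\end{equation}
Since $d^{1-n}=(n-1)\int_d^\infty r^{-n}dr$, the bound on the kernel of $\cE$ then gives
\[
\int_I|E_p(s,X(s,z_*))|\,ds\leq C\int_0^\infty\mathcal N(r)\frac{dr}{r^n}\leq CQ^{1/2}\int_0^\infty\min\big(r^{n-1+1/24},m(t_0)\big)\frac{dr}{r^n}.
\]
The last integral is $Cm(t_0)^{1/49}$ if $n=3$, and $Cm(t_0)^{1/25}$ if $n=2$. As $m\leq M$, the lemma follows. It remains to prove \eqref{Claim}, and we may assume that $r\leq1/4$.

\medskip\noindent
{\bf 1.} \emph{Parts of small density.} Suppose that $0\leq\tilde\rho\leq\min(\rho_p(s),CQ^n)$. By Lemma \ref{Lem:Energy} and H\"older's inequality, the integral of $\tilde\rho$ on a ball of radius $r$ is at most
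\[
C\min\big(r^{2n/(n+2)},Q^nr^n\big)\leq CQ^{n/2}r^{n/2+n/(n+2)}\leq CQ^{3/2}r^{n-1+1/10}.
\]
Hence any part of the integral $\mathcal N(r)$ which corresponds, at each time, to a spatial density $O(Q^n)$ satisfies \eqref{Claim}. This applies to the times $s\leq1/Q$, since the velocities have then changed by at most $Q$, and $\rho_p(s)\leq CQ^n$ by \eqref{Decay}. From now on we consider only times $s\geq1/Q$, for which Lemma \ref{Lem:Slab} is available.

\medskip\noindent
{\bf 2.} \emph{The case $n=2$.} By \eqref{SlabMeasure}, $\rho_p\leq CQR+R^{-2}\int|v|^2p\,dv$ for all $R>0$. Hence $\rho_p^3\leq CQ^2\int|v|^2p\,dv$ and $\|\rho_p\|_{L^3}\leq CQ^{2/3}$. A ball of radius $r$ carries a mass at most $CQ^{2/3}r^{4/3}$, which gives \eqref{Claim}.

\medskip\noindent
{\bf 3.} \emph{The case $n=3$.} Let $U=V(t_0,z_*)$ and $u(z)=V(t_0,z)-U$. If $|V(s,z)|\leq2Q$ or $|u(z)|<4Q$, then $V(s,z)\in B(0,3Q)\cup B(U,5Q)$. As $p\leq\|f_0\|_\infty$, these pairs $(s,z)$ are covered by point 1, and we discard them. For the other pairs,
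\begin{equation}
\label{Comparable}
|u(z)|\geq4Q,\qquad |V(t_0,z)|\geq|V(s,z)|/2 .
\end{equation}
By $(H_Q)$, Lemma \ref{Lem:Lattice} applies to a lift $Y$ of $X(\cdot,z)-X(\cdot,z_*)$, with $u=u(z)$.

Take $q=r^{-1/12}$. Let $\mathcal N_1$ be the contribution of the points $z$ such that $\dist(u(z),\R\ell)<7qQ$ for some $\ell\in\Z^3$ with $0<|\ell|\leq q$. Let $\mathcal N_2$ be the contribution of the other ones. In each case we fix $R>0$ and distinguish two regions.
\begin{itemize}
\item[--] Where $|V(s,z)|\leq R$, we change variables by the flow at each time $s$, and use $p\leq\|f_0\|_\infty$. This region contributes at most $Cr^3/Q$ times the measure of the set of possible velocities.
\item[--] Where $|V(s,z)|>R$, we use $w(s,z)\leq w(t_0,z)$ and integrate first in time. By \eqref{Comparable} and Lemma \ref{Lem:Energy}, the points $z$ involved have a mass at most $C/R^2$ at time $t_0$. This region contributes at most $C/R^2$ times the bound on $\tau$ from Lemma \ref{Lem:Lattice}.
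\end{itemize}
For $\mathcal N_1$, the velocity $V(s,z)$ lies within distance $8qQ$ of one of the $O(q^3)$ lines $U+\R\ell$. These cylinders meet $B(0,R)$ in a set of measure at most $Cq^5Q^2R$. With part (a) of Lemma \ref{Lem:Lattice} and $R=(r^2q^5Q^2)^{-1/3}$, we obtain
\[
Q\mathcal N_1\leq C\Big(r^3q^5Q^2R+\frac r{R^2}\Big)\leq CQ^{4/3}q^{10/3}r^{7/3}=CQ^{4/3}r^{2+1/18}.
\]
For $\mathcal N_2$, we use \eqref{SlabMeasure} and part (b) of Lemma \ref{Lem:Lattice}. With $R=(r^2qQ)^{-1/4}$, we obtain
\[
Q\mathcal N_2\leq C\Big(r^3QR^2+\frac r{qR^2}\Big)\leq CQ^{1/2}q^{-1/2}r^2=CQ^{1/2}r^{2+1/24}.
\]
This completes the proof of \eqref{Claim}.
\end{proof}

\begin{lem}
\label{Lem:Global}
The system \eqref{Limit} has a unique global solution. For all $z$ and all $t\geq0$,
\begin{equation}
\label{MeanForce}
\int_t^{t+1}|E_p(s,X(s,z))|\,ds\leq Cm(t)^{1/49}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Global}]
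Consider first a solution on $[0,T]$. If $(H_Q)$ holds, Lemma \ref{Lem:Force} and the bound on $E_c$ show that the integral of $|E|$ along a characteristic, over a time $2/Q$, is at most $CQ^{1/2}$. So there is $Q_0\geq2$, independent of $T$, such that $(H_Q)$ implies $(H_{Q/2})$ whenever $Q\geq Q_0$. After finitely many steps, we conclude that $(H_{Q_0})$ holds.

Now let $T$ be given. For a solution on any interval $[0,T']\subset[0,T]$ we have just shown that $|V(t,z)-v|\leq Q_0(1+Q_0T)$. By \eqref{Decay}, $0\leq\varrho_\infty[E]\leq A_T$ on $[0,T']$, with $A_T\geq\|\rho_{f_0}\|_\infty$ independent of $T'$. Apply Lemma \ref{Lem:FP} on $[0,T]$ with $A=A_T+1$. As long as $\varrho_\infty[E]\leq A$, the field obtained solves \eqref{Limit}, and so $\varrho_\infty[E]\leq A-1$. By continuity it solves \eqref{Limit} on $[0,T]$.

Two solutions on $[0,T]$ solve the same truncated equation for $A$ large, hence they coincide. This gives a unique global solution. Finally \eqref{MeanForce} follows from Lemma \ref{Lem:Force} with $Q=Q_0$.
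\end{proof}

\subsection{Decay of the mass}

From now on $E$ is the global solution. There is a nonempty open set of points $(x,v)$ where $f_0(x,v)>0$ and $a(x)>0$. On this set $D(1,z)>0$, so that $\mu(1)>0$. For $t\geq2$ we have $E_c=\mu(t)\cE[\sigma_*]$, and \eqref{Push} gives
\begin{equation}
\label{Push2}
e\cdot E_c(t,x)\geq\frac{\delta\mu(1)}2-\delta Ma(x)\qquad\text{for }t\geq2 .
\end{equation}

\begin{lem}
\label{Lem:Mass}
There is $C>0$ such that $m(t)\leq C/(1+t)$ for all $t\geq0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Mass}]
Let $P(t)=\int w\,e\cdot V\,dz$. By \eqref{Action} the field $E_p$ does not contribute to the variation of $P$, so that
\[
\int_2^t\!\!\int w\,e\cdot E_c(s,X)\,dz\,ds=P(t)-P(2)-\int_2^t\!\!\int\partial_sw\;e\cdot V\,dz\,ds .
\]
By the Cauchy-Schwarz inequality, $|P|\leq(2MK)^{1/2}$, and the last integral is at most $(2MK_a)^{1/2}$ in modulus. By Lemma \ref{Lem:Energy}, the right-hand side is bounded uniformly in $t$. Besides, for each $z$,
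\[
\int_0^\infty\chi(D)\,a(X)\,ds\leq\int_0^\infty\chi(D)\,\partial_sD\,ds\leq1,
\]
and hence $\int_0^\infty\!\int w\,a(X)\,dz\,ds\leq M$. With \eqref{Push2} we get
\[
\frac{\delta\mu(1)}2\int_2^\infty m(s)\,ds\leq C+\delta M^2 .
\]
Since $m$ is nonincreasing, this proves the lemma.
\end{proof}

\subsection{All characteristics are absorbed}

By \eqref{Push2}, a particle which avoids the support of $a$ is steadily accelerated along $e$. For a slow particle this conflicts with the balance of its energy. A fast particle, however, might turn without gaining energy. The next lemma excludes both possibilities. It rests on a remark familiar from the convex case of Nekhoroshev's theory \cite{Nek}: a Fourier mode $k$ acts only when $k\cdot v$ is small, and it pushes in the direction of $k$.

\begin{lem}
\label{Lem:NoAcc}
Let $\Psi\in C^\infty(\T^n;\R)$ and $\eta>0$. There is $\eta'>0$ such that, if $T\geq1/\eta'$ and $X\in C^2([0,T];\T^n)$,
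\[
\int_0^T|X''-\nabla\Psi(X)|\,dt\leq\eta'T\quad\Longrightarrow\quad|X'(T)-X'(0)|\leq\eta T .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:NoAcc}]
Otherwise there are $T_j\to\infty$ and curves $X_j$ such that
\[
u_j(t):=\frac{X_j'(T_jt)-X_j'(0)}{T_j}=\int_0^t\nabla\Psi(X_j(T_js))\,ds+o(1)
\]
uniformly on $[0,1]$, with $|u_j(1)|>\eta$ and $\int_0^{T_j}|X_j''|=O(T_j)$. After extraction, $u_j$ converges uniformly to a Lipschitz function $u$, and for each $k\in\Z^n$,
\[
\frac{k\cdot X_j'(0)}{T_j}\to c_k\in[-\infty,+\infty],\qquad
\exp\big(2\pi i\,k\cdot X_j(T_j\,\cdot)\big)\rightharpoonup\xi_k\quad\text{weakly-$*$ in }L^\infty(0,1).
\]
Thus $u'=\sum_k2\pi i\,\hat\Psi(k)\,\xi_k\,k$ almost everywhere, the series being absolutely convergent.

Let $O_k$ be the relatively open set of times $t\in[0,1]$ such that $c_k+k\cdot u(t)\neq0$. On a compact interval $J\subset O_k$, we have $|k\cdot X_j'(T_jt)|\geq cT_j$ for some $c>0$ and all large $j$. An integration by parts gives
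\[
\Big|\int_{T_jJ}\exp\big(2\pi i\,k\cdot X_j(t)\big)\,dt\Big|\leq\frac C{T_j}+\frac C{T_j^2}\int_0^{T_j}|X_j''|\,dt\longrightarrow0 .
\]
Hence $\xi_k=0$ almost everywhere on $O_k$. Outside $O_k$ the Lipschitz function $k\cdot u$ is constant, so that $k\cdot u'=0$ almost everywhere there. It follows that
\[
|u'|^2=\sum_k2\pi i\,\hat\Psi(k)\,\xi_k\,(k\cdot u')=0\quad\text{almost everywhere}.
\]
This contradicts $u(0)=0$ and $|u(1)|\geq\eta$.
\end{proof}

We state the conclusion in a form which will also serve in Section \ref{Sec:Time}.

\begin{lem}
\label{Lem:Criterion}
Let $\mu_*,C_*>0$. There is $T_1\geq2$, depending only on $\mu_*$, $C_*$, $M$ and the objects $a,e,\delta,\theta,\alpha,h$, such that \eqref{Extinction} holds as soon as
\begin{equation}
\label{Criterion}
\mu(1)\geq\mu_*,\qquad \sup_z\int_0^{T_1}\big(|E_p(s,X(s,z))|+m(s)\big)\,ds\leq C_*T_1^{48/49}.
\end{equation}
\end{lem}

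\begin{proof}[Proof of Lemma \ref{Lem:Criterion}]
In this proof, $C$ depends only on the quantities listed in the statement. Write $M\cE[\sigma_*]=\nabla\Psi$. For $t\geq2$ we have $E-\nabla\Psi=E_p-m(t)\cE[\sigma_*]$. So the integral of $|E-\nabla\Psi|$ along any characteristic, over $[0,T_1]$, is at most $CT_1^{48/49}$. If $T_1$ is large, Lemma \ref{Lem:NoAcc} gives
\[
|V(T_1,z)-v|\leq\frac{\delta\mu_*}4T_1\qquad\text{for all }z=(x,v) .
\]
On the other hand, by \eqref{Push2},
\[
e\cdot(V(T_1,z)-v)\geq\frac{\delta\mu_*}2T_1-CT_1^{48/49}-\delta M\int_0^{T_1}a(X(s,z))\,ds .
\]
For $T_1$ large, these two inequalities imply \eqref{Extinction}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:Ext}]
Existence and uniqueness are given by Lemma \ref{Lem:Global}. By \eqref{MeanForce} and Lemma \ref{Lem:Mass}, there is $C_*$ such that \eqref{Criterion} holds for every $T_1\geq2$, with $\mu_*=\mu(1)$. Lemma \ref{Lem:Criterion} gives \eqref{Extinction}. As $\jp V\geq1$, we then have $D(t,z)\geq2$ for $t\geq T_1$, and $p(t)=0$.
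\end{proof}

\section{Global controllability}
\label{Sec:Global}

We now prove Proposition \ref{Prop:Store} with
\begin{equation}
\label{FinalTime}
T=T_1+4,
\end{equation}
where $T_1\geq2$ is any time for which \eqref{Extinction} holds. In this section, constants may depend on $T$.

\subsection{Design of the reference solution}

Let $\overline p$ and $\overline\mu$ be the distribution and the collected mass of the solution of the limit system. For $t\geq T_1$ we have $\overline p=0$ and $\overline\mu=M$, and the beam can be switched off. Let $\overline\alpha:[0,T]\to[0,1-\theta]$ be smooth, equal to $\alpha$ on $[0,T_1]$ and to $0$ on $[T_1+1,T]$. The masses assigned to the beam and to the reservoir in $\omega$ are the $C^1$ functions
\[
\beta=\overline\alpha\,\overline\mu,\qquad \overline\nu=\overline\mu-\beta .
\]
They satisfy
\begin{equation}
\label{Margin}
\beta\geq0,\qquad \beta=0\ \text{ on }[0,1]\cup[T_1+1,T],\qquad \overline\nu\geq\theta\,\overline\mu(1)>0\ \text{ on }[1,T].
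\end{equation}
The reference density and the reference field are
\[
\overline\varrho=\rho_{\overline p}+\beta\sigma+\overline\nu\rho_h,\qquad \overline E=\cE[\overline\varrho]\in\cX_T .
\]
On $[0,T_1]$, the field $\overline E$ is the solution of \eqref{Limit}. Hence it satisfies \eqref{Extinction}, and $p_{\overline E}=\overline p$ on the whole of $[0,T]$.

\subsection{Fixed point operator}

By \eqref{Sigma}, $e\cdot\nabla\sigma$ has compact support in $\omega$. Choose $b\in C_c^\infty(\omega)$ with $b\geq a+2|e\cdot\nabla\sigma|$. Since $\sigma\geq1/2$, the function
\[
S=e\cdot\nabla\sigma+b\sigma\in C_c^\infty(\omega)
\]
is nonnegative. Let $\cZ\in C_c^\infty(B(0,1))$ be nonnegative and of integral one. For a large parameter $\Lambda$, which is the speed of the beam, we set $\cZ_\Lambda(v)=\cZ(v-\Lambda e)$.

Given $E\in\cX_T$, let $g_E$ be the solution of
\begin{equation}
\label{Beam}
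\cT_Eg_E+\Lambda b\,g_E=\Lambda\beta(t)S(x)\cZ_\Lambda(v),\qquad g_E(0)=0 .
\end{equation}
Writing $(X,V)(s)=Z_E(s,t,z)$, we have
\[
g_E(t,z)=\Lambda\int_0^t\beta(s)S(X(s))\cZ_\Lambda(V(s))\exp\Big(-\Lambda\int_s^tb(X(\tau))\,d\tau\Big)ds .
\]
To remove the beam exactly at the end, take a smooth function $\zeta\geq0$, equal to $0$ on $[0,T_1+1]$ and to $1$ on $[T_1+2,T]$, and put
\[
\tilde g_E(t,z)=g_E(t,z)\,\chi\Big(4\int_0^t\zeta(s)a(X(s))\,ds\Big).
\]
The functions $g_E$ and $\tilde g_E$ are $C^1$ and nonnegative. They vanish for $t\leq1$, and for $|v-\Lambda e|\geq1+T\|E\|_\infty$. The rest of the mass is kept in the reservoir:
\begin{equation}
\label{Deff}
\nu_E(t)=\mu_E(t)-\int\tilde g_E(t,z)\,dz,\qquad f_E=p_E+\tilde g_E+\nu_Eh,\qquad \varrho_\Lambda[E]=\rho_{f_E}.
\end{equation}
By construction $f_E$ has mass $M$ at all times. From \eqref{Flow}, \eqref{Boundsp} and the formulas above, $\varrho_\Lambda$ is regular for each fixed $\Lambda$.

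\subsection{Existence of a fixed point}

We first check that a fast beam has nearly the density $\beta\sigma$, whatever the field.

\begin{lem}
\label{Lem:Beam}
For each $B>0$ there are $C,\Lambda_0>0$ such that, if $\Lambda\geq\Lambda_0$ and $E\in\cX_T$ satisfies $\|E\|_\infty\leq B$, then
\[
\|\rho_{\tilde g_E}-\beta\sigma\|_\infty\leq\frac C\Lambda,\qquad \tilde g_E(t)=0\ \text{ for }t\geq T_1+3 .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Beam}]
Let $d=g_E-\beta\sigma\cZ_\Lambda$. It vanishes at $t=0$, and for $|v-\Lambda e|\geq1+TB$. By the definition of $S$, the terms of order $\Lambda$ cancel in the right-hand side of its equation:
\[
\cT_Ed+\Lambda b\,d=-\beta'\sigma\cZ_\Lambda-\beta\,\cZ_\Lambda\,(v-\Lambda e)\cdot\nabla\sigma-\beta\sigma\,E\cdot\nabla\cZ_\Lambda .
\]
This right-hand side is bounded independently of $\Lambda$. Along a characteristic which meets the set $\{|v-\Lambda e|\leq1+TB\}$, we have $|V-\Lambda e|\leq1+2TB$ at all times. By \eqref{Psi},
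\[
\frac d{d\tau}\psi(X)=\Lambda\big(1-a(X)\big)+(V-\Lambda e)\cdot\nabla\psi(X).
\]
Thus, for $\Lambda$ large and $s\leq t$,
\begin{equation}
\label{Damping}
\Lambda\int_s^ta(X(\tau))\,d\tau\geq\frac\Lambda2(t-s)-2\|\psi\|_\infty .
\end{equation}
As $b\geq a$, Duhamel's formula gives $|d|\leq C/\Lambda$. For $t\leq T_1+1$ we have $\tilde g_E=g_E$. For $t\geq T_1+1$ we have $\beta=0$ and $0\leq\tilde g_E\leq d$. Integrating in $v$ over a ball of radius $1+TB$, we obtain the first assertion.

By \eqref{Damping}, the integral of $a(X)$ over $[T_1+2,T_1+3]$ is at least $1/4$ for $\Lambda$ large. This gives the second assertion.
\end{proof}

\begin{lem}
\label{Lem:Exist}
For all large $\Lambda$, there is $E\in\cX_T$ such that $E=\cE[\varrho_\Lambda[E]]$ and
\[
\|E-\overline E\|_\infty+\|\nu_E-\overline\nu\|_\infty\leq C/\Lambda,
\]
with $C$ independent of $\Lambda$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Exist}]
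Let $A=\|\overline\varrho\|_\infty+1$. Lemma \ref{Lem:FP} provides $E=\cE[\Pi_A\varrho_\Lambda[E]]$. Both $E$ and $\overline E$ are bounded by $B=C_nA$, which does not depend on $\Lambda$. We compare $p_E$ with $p_{\overline E}=\overline p$ by \eqref{Boundsp}, using the factor $L_{\overline E}(T)$, which does not depend on $\Lambda$ either. Together with Lemma \ref{Lem:Beam}, this gives
\[
|\nu_E(t)-\overline\nu(t)|+\|(\varrho_\Lambda[E]-\overline\varrho)(t)\|_\infty\leq\frac C\Lambda+C\int_0^t\|(E-\overline E)(s)\|_\infty\,ds .
\]
Since $\Pi_A\overline\varrho=\overline\varrho$, we also have $\|(E-\overline E)(t)\|_\infty\leq C\|(\varrho_\Lambda[E]-\overline\varrho)(t)\|_\infty$. By Gronwall's lemma, all these differences are $O(1/\Lambda)$. For $\Lambda$ large we get $|\varrho_\Lambda[E]|\leq A$, and the truncation plays no role.
\end{proof}

\subsection{The fixed point is a physical trajectory}

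\begin{proof}[Proof of Proposition \ref{Prop:Store}]
Let $E$ be given by Lemma \ref{Lem:Exist}, and let $f=f_E$. This function is $C^1$, satisfies \eqref{Decay}, starts from $f_0$, has mass $M$, and creates the field $E$. It solves \eqref{Vlasov} with the continuous control
\[
G=\cT_Ep_E+\cT_E\tilde g_E+\cT_E(\nu_Eh)=O(\jp v^{-\gamma-1}).
\]
Each of the three terms vanishes for $x\notin\omega$, because $a$, $b$, $S$ and $h$ have compact support in $\omega$. Since $\chi'(0)=0$, the first term vanishes at $t=0$, and $\nu_E(0)=\nu_E'(0)=0$. Hence $G(0)=0$.

The functions $p_E$ and $\tilde g_E$ are nonnegative. On $[0,1]$ we have $\nu_E=\mu_E\geq0$. On $[1,T]$, \eqref{Margin} and Lemma \ref{Lem:Exist} give $\nu_E>0$ for $\Lambda$ large. So $f\geq0$.

Finally, by \eqref{Flow} and Lemma \ref{Lem:Exist}, the characteristics of $E$ and $\overline E$ are at a distance $O(1/\Lambda)$, uniformly in $z$. As $\overline E$ satisfies \eqref{Extinction}, for $\Lambda$ large we have
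\[
D_E(T_1,z)\geq\int_0^{T_1}a(X_E(s,0,z))\,ds\geq1\qquad\text{for all }z .
\]
Thus $p_E(t)=0$ for $t\geq T_1$. By Lemma \ref{Lem:Beam} and \eqref{Deff}, $f(t)=Mh$ for $t\geq T_1+3=T-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Apply Proposition \ref{Prop:Store} to $f_0$ and to $\check f_1$, and let $T_0$ be the sum of the two durations. Since $\check h=h$, the reversal of the second trajectory is equal to $Mh$ during a unit of time, and ends at $f_1$. We follow the first trajectory, stay at $Mh$ for a time $T-T_0$, and then follow the reversal of the second one.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Reach}}

Condition (i) is sufficient, since a free trajectory starting in $\cD$ is physical. If $f_0$ is visible, we follow its free trajectory until some particles are in $\omega$, and then apply Proposition \ref{Prop:Store}. The control of that proposition vanishes at the initial time, so that the resulting function is $C^1$, and it is a physical trajectory from $f_0$ to $Mh$. If $\check f_1$ is visible too, we conclude as for Theorem \ref{Thm:Main}. So (ii) is sufficient.

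By reversibility, the necessity follows from the next lemma.

\begin{lem}
\label{Lem:Invisible}
If $f_0\in\cD$ is not visible, every physical trajectory starting from $f_0$ is free.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Invisible}]
Let $f$ be such a trajectory on $[0,T]$, with field $E$ and control $G$. The map which sends a field $E'$ to the density of $f_0(Z_{E'}(0,t,z))$ is regular. Let $\tilde E$ be given by Lemma \ref{Lem:FP} for this map, with $A=\|\rho_f\|_\infty+1$, and let $\tilde f(t,z)=f_0(Z_{\tilde E}(0,t,z))$. Let $[0,T']$ be the largest interval in $[0,T]$ on which $\rho_{\tilde f}\leq A$. There $\tilde f$ is a free trajectory, and by assumption it vanishes for $x\in\omega$.

Set $d=\tilde f-f$ on $[0,T']$. Since $f\geq0$, we have $d\leq0$ for $x\in\omega$. Hence $G=0$ wherever $d>0$. Integrating \eqref{Difference} along the characteristics of $E$, we obtain
\[
\|d_+(t)\|_{L^1}\leq C\int_0^t\|d(s)\|_{L^1}\,ds .
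\]
The two trajectories have the same mass, so that $\|d\|_{L^1}=2\|d_+\|_{L^1}$. By Gronwall's lemma, $f=\tilde f$ on $[0,T']$. In particular $\rho_{\tilde f}(T')\leq A-1$, and so $T'=T$.
\end{proof}

\section{The minimal time}
\label{Sec:Time}

In this section we prove Theorem \ref{Thm:Time}.

\subsection{Lower bounds}

\begin{lem}
\label{Lem:Lower}
Let $f$ be a physical trajectory of mass $M>0$ on $[0,T]$. Let $0<r<1/4$, $u>0$ and $\mathcal B=B(x_*,2r)\times B(v_*,2u)$. Assume that $B(x_*,2r)\cap\omega=\emptyset$ and $\inf_{\mathcal B}f(0)>\sup_{\mathcal B}f(T)$. Then, with $c>0$ depending only on $n$,
\[
T\geq\min\Big(\frac r{|v_*|+2u},\ \frac{c\,u\,r^n}M\Big).
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Lower}]
Let $E$ be the field of $f$, and $\mathcal B'=B(x_*,r)\times B(v_*,u)$. The function $f$ is constant along a characteristic as long as it stays in $\mathcal B$. So every characteristic starting in $\mathcal B'$ leaves $\mathcal B$ by the time $T$. Suppose that $T(|v_*|+2u)<r$. Then it leaves through the boundary in velocity, and
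\[
\int_0^T|E(t,X_E(t,0,z))|\,\mathbf 1_{\mathcal B}(Z_E(t,0,z))\,dt\geq u\qquad\text{for all }z\in\mathcal B' .
\]
By \eqref{Physical}, $\|E(t)\|_{L^1}\leq C\|\rho_f(t)\|_{L^1}=CM$. Integrating over $\mathcal B'$ and changing variables by the flow, we get $u|\mathcal B'|\leq CTMu^n$. This is the desired bound.
\end{proof}

\subsection{An upper bound for small data}

For $\lambda=\eps^{-1/2}$, the scaling \eqref{Scaling} maps $\eps f_i$ to
\[
f_{i,\eps}(x,v)=\eps^{n/2}f_i(x,\sqrt\eps\,v),
\]
which has the same spatial density as $f_i$. Therefore
\begin{equation}
\label{Rescaled}
T_{\min}(\eps f_0,\eps f_1)=\eps^{-1/2}\,T_{\min}(f_{0,\eps},f_{1,\eps}).
\end{equation}

\begin{lem}
\label{Lem:Upper}
Let $f_0$ be as in Proposition \ref{Prop:Store}. For small $\eps$, the conclusion of that proposition holds for $f_{0,\eps}$ with a time $T$ independent of $\eps$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Upper}]
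The objects of Section \ref{SS:Design} can be chosen independently of $\eps$, since $\rho_{f_{0,\eps}}=\rho_{f_0}$. Let $E$ be the global solution of the limit system with datum $f_{0,\eps}$. As long as $\int_0^t\|E(s)\|_\infty\,ds\leq\eps^{-1/2}$, we have
\[
p(t,x,v)\leq C\eps^{n/2}\jp{\sqrt\eps\,v}^{-\gamma-2},
\]
and hence $\rho_p\leq C$ and $\|E(t)\|_\infty\leq B$. Here $C$ and $B\geq1$ are independent of $t$ and $\eps$. By continuity, these bounds hold up to the time $T_\eps=\eps^{-1/2}/B$.

On $[0,T_\eps]$ the property $(H_Q)$ thus holds with $Q=B$. Lemma \ref{Lem:Slab} gives, for $1\leq t\leq T_\eps$,
\[
\rho_p(t,x)\leq C\int_{S_B}\eps^{n/2}\jp{\sqrt\eps\,v}^{-\gamma-2}\,dv\leq C\sqrt\eps .
\]
So for $\eps$ small we have $\mu(1)\geq M/2$ and $\int_0^{T_\eps}(\|E_p(s)\|_\infty+m(s))\,ds\leq C_*$, with $C_*$ independent of $\eps$. Let $T_1$ be given by Lemma \ref{Lem:Criterion} for $\mu_*=M/2$ and this $C_*$. As soon as $T_\eps\geq T_1$, the condition \eqref{Criterion} holds, and so does \eqref{Extinction}. We conclude by \eqref{FinalTime}.
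\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Time}]
By reversibility, we may assume that $f_0(x_*,v_*)>f_1(x_*,v_*)$. By continuity there is $r>0$ such that, for every $u\leq r$, the assumptions of Lemma \ref{Lem:Lower} hold for all physical trajectories from $f_0$ to $f_1$, and for all those from $\eps f_0$ to $\eps f_1$. The choice $u=r$ gives $T_{\min}(f_0,f_1)>0$.

If $v_*=0$, we apply the lemma with the mass $\eps M$ and $u=\sqrt\eps$. This yields
\[
T_{\min}(\eps f_0,\eps f_1)\geq\eps^{-1/2}\min\big(r/2,\ cr^n/M\big).
\]
Finally, Lemma \ref{Lem:Upper} applied to $f_0$ and $\check f_1$, followed by the gluing used for Theorem \ref{Thm:Main}, shows that $T_{\min}(f_{0,\eps},f_{1,\eps})$ is bounded as $\eps\to0$. The upper bound follows from \eqref{Rescaled}.
\end{proof}

\end{document}
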